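\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dt}{\delta}
\newcommand{\CA}{$C^*$-algebra}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\Lsc}{\mathrm{Lsc}}
\newcommand{\CO}{\mathrm{CO}}
\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}

\title{The range of the invariant for non-simple amenable $C^*$-algebras: cones of traces and primitive ideal spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

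\maketitle

\begin{abstract}
We determine which topological cones occur as the cone of lower semicontinuous traces of a separable amenable \CA. They are the cones of functionals on countably based $\Cu$-semigroups which satisfy (O5) and (O6). It follows that every second countable, locally compact, sober space is the primitive ideal space of a separable amenable \CA, and that every separable \CA\ has the same ideal lattice and the same cone of quasitraces as an amenable one.
\end{abstract}

\tableofcontents

\vspace{0.3in}

The work of Gong, Lin and Niu (\cite{GLN1}, \cite{GLN2}) has two halves. One is an isomorphism theorem for finite simple amenable $\mathcal Z$-stable \CA s. The other says which values the invariant takes. When simplicity is dropped, the tracial simplex has to be replaced by the cone $T(A)$ of all lower semicontinuous traces with values in $[0,\infty]$ (see \cite{ERS}). The idempotents of this cone form the ideal lattice of $A$. This paper determines the range of $T(A)$, with no restriction on the ideal structure.

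\vspace{0.1in}

{\bf Theorem} (see Theorem \ref{Main}).
For a topological cone $C$, the following are equivalent:
\begin{enumerate}
\item $C\cong T(A)$ for a separable amenable \CA\ $A$;
\item the same holds with an $A$ all of whose ideals and quotients satisfy the UCT;
\item $C$ is isomorphic to the cone of lower semicontinuous 2-quasitraces of a separable \CA;
\item $C$ is isomorphic to the cone of functionals on a countably based $\Cu$-semigroup which satisfies (O5) and (O6).
\end{enumerate}

The case in which every trace is idempotent describes the primitive ideal spaces of separable \CA s.

\vspace{0.1in}

{\bf Theorem} (see Theorem \ref{Dini}).
A topological space is homeomorphic to the primitive ideal space of a separable \CA\ if and only if it is second countable, locally compact and sober. The \CA\ can always be chosen to be amenable.

\vspace{0.1in}

The necessity of these three conditions goes back to Dixmier (see \cite{Dix}). Kirchberg called such spaces Dini spaces, and asked whether all of them occur (see \cite{K-Dini}). Bratteli and Elliott \cite{BE} realized those with a basis of compact open sets, by AF-algebras. Harnisch and Kirchberg \cite{HK} showed that a Dini space is the primitive ideal space of a separable amenable \CA\ if and only if it receives a pseudo-open, pseudo-epimorphic map from a locally compact Polish space. They left open whether such a map always exists. For traces, Blackadar \cite{Bl} and Goodearl \cite{Go} realized all metrizable Choquet simplices, and Moodie and Robert \cite{MR} described the cones $T(A)$ of AF-algebras. As far as we know, neither of the two theorems above was known in general. See Remark \ref{Rfinal} for what they do not cover.

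The proof runs as follows. Starting from an abstract semigroup $S$, we build a locally compact Hausdorff space $Y$ and an integral $\phi$ on $Y$ with values in $S$ (Sections 2 and 3). We then find one positive operator $k$, a weighted sum of partially defined continuous maps of $Y$, whose subinvariant measures are exactly the functionals on $S$ (Sections 4 and 5). Finally, these measures are shown to be all the traces of a Toeplitz algebra associated with $k$ (Section 6).

\section{Cones of traces and cones of functionals}

\begin{df}\label{DT}
Let $A$ be a \CA. Denote by $T(A)$ the set of additive, positively homogeneous, lower semicontinuous maps $\tau:A_+\to[0,\infty]$ with $\tau(0)=0$ and $\tau(a^*a)=\tau(aa^*)$ for all $a\in A$. A net $\tau_i$ converges to $\tau$ if
\[
\limsup_i\tau_i((a-\ep)_+)\le\tau(a)\le\liminf_i\tau_i(a)\quad\text{for all } a\in A_+\text{ and }\ep>0.
\]
Then $T(A)$ is a compact Hausdorff cone (Theorem 3.7 of \cite{ERS}), and restriction to a $C^*$-subalgebra is continuous. The cone $QT(A)$ of lower semicontinuous 2-quasitraces is topologized in the same way. Isomorphisms of cones are homeomorphisms which respect addition and multiplication by positive scalars.

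Ideals are always closed and two-sided. For an ideal $J$, let $\tau_J$ be $0$ on $J_+$ and $\infty$ elsewhere. The $\tau_J$ are exactly the elements of $T(A)$, or of $QT(A)$, with $\tau+\tau=\tau$. We will use the following standard facts.
\begin{itemize}
\item[(T1)] If $\tau\in T(A)$, the closed span $J_\tau$ of $\{a\in A_+:\tau(a)<\infty\}$ is an ideal, and $\tau$ is finite on the positive part of the Pedersen ideal of $J_\tau$.
\item[(T2)] If $H\subset A$ is a hereditary $C^*$-subalgebra, every element of $T(H)$ extends to an element of $T(A)$. The extension is unique on the ideal generated by $H$.
\end{itemize}
\end{df}

\begin{df}\label{DCu}
Let $S$ be a positively ordered abelian monoid. Write $x\ll y$ if, whenever $y\le\sup_ny_n$ for an increasing sequence $(y_n)$, one has $x\le y_n$ for some $n$. One calls $S$ a {\it $\Cu$-semigroup} if increasing sequences have suprema, every element is the supremum of a $\ll$-increasing sequence, and addition respects $\ll$ and suprema of increasing sequences. It is {\it countably based} if there is a countable subset $\mathcal B$ (a basis) such that $x'\ll x$ implies $x'\le b\ll x$ for some $b\in\mathcal B$. Each element is then the supremum of an increasing sequence in $\mathcal B$. The two further axioms are:
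\begin{itemize}
\item[(O5)] if $x'\ll x\le y$, there is $c\in S$ with $x'+c\le y\le x+c$;
\item[(O6)] if $x'\ll x\le y+z$, there are $y'\le x,y$ and $z'\le x,z$ with $x'\le y'+z'$.
\end{itemize}
A {\it functional} is a map $\lambda:S\to[0,\infty]$ which preserves $0$, addition, order and suprema of increasing sequences. The functionals form a compact Hausdorff cone $F(S)$, in which $\lambda_i\to\lambda$ if $\limsup_i\lambda_i(x')\le\lambda(x)\le\liminf_i\lambda_i(x)$ whenever $x'\ll x$ (see \cite{ERS} and \cite{Rob}).

If $B$ is a separable \CA, then $\Cu(B)$ is a countably based $\Cu$-semigroup which satisfies (O5) and (O6) (see \cite{CEI}, \cite{RW} and \cite{Rob}). Moreover $F(\Cu(B))\cong QT(B)$ (Theorem 4.4 of \cite{ERS}). If $B$ is exact, then $QT(B)=T(B)$ (see \cite{Ha} and Remark 2.29 of \cite{BK}).
\end{df}

For $x$ in a $\Cu$-semigroup $S_0$, let $\hat x$ be the function $\lambda\mapsto\lambda(x)$ on $F(S_0)$. Denote by $(S_0)_\R$ the set of suprema of increasing sequences of functions of the form $\frac1n\hat x$. One says that $S_0$ has {\it real multiplication} if $x\mapsto\hat x$ is an isomorphism onto $(S_0)_\R$. Let $\cW$ be the simple, monotracial, stably projectionless algebra of \cite{Jac}.

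\begin{thm}[Robert; 3.1.1, 3.2.1, 4.1.1 and 5.1.2 of \cite{Rob}]\label{Rob}
Let $S_0$ be a $\Cu$-semigroup which satisfies {\rm (O5)} and {\rm (O6)}, and put $S=(S_0)_\R$.
\begin{enumerate}
\item With pointwise addition, order and suprema, $S$ is a $\Cu$-semigroup which satisfies {\rm (O5)} and is closed under multiplication by elements of $(0,\infty]$. It depends only on the topological cone $F(S_0)$, and $F(S)\cong F(S_0)$.
\item If $x_p'\ll x_p$ and $\sum_px_p\le\sum_iy_i$ in $S$ (finite sums), then there are $h_{pi}\in S$ such that
\begin{equation}\label{Ref}
x_p'\ll\sum_ih_{pi}\le x_p\quad\text{and}\quad\sum_ph_{pi}\le y_i\quad\text{for all } p \text{ and } i.
\end{equation}
\item For every \CA\ $B$, one has $\Cu(B\otimes\cW)\cong\Cu(B)_\R$.
\end{enumerate}
\end{thm}

In Sections 2 to 5 we fix a countably based $S_0$ as in Theorem \ref{Rob}, and put $S=(S_0)_\R$. The positive rational multiples of the functions $\hat b$, with $b$ in a basis of $S_0$, form a countable basis $\mathcal B$ of $S$. We use the convention $0\cdot\infty=0$. Since the elements of $S$ are functions with values in $[0,\infty]$, one has $x=\sup_{t<1}tx$, and
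\begin{equation}\label{Canc}
x+z\le y+z\quad\text{implies}\quad x\le y+\ep z\quad\text{for all }\ep>0.
\end{equation}
Integrals of $S$-valued functions of a real variable are taken pointwise.

\begin{df}\label{DLsc}
Let $Y$ be a second countable locally compact Hausdorff space. Denote by $\Lsc(Y)$ the set of lower semicontinuous functions $Y\to[0,\infty]$. There is a countable set $\mathcal D\subset C_c(Y)_+$ such that every $F\in\Lsc(Y)$ is the supremum of an increasing sequence in $\mathcal D$.

Each $\mu\in T(C_0(Y))$ extends uniquely to a map $\Lsc(Y)\to[0,\infty]$ which preserves $0$, addition, order and suprema of increasing sequences, and every such map arises in this way. We call these maps {\it measures} on $Y$; they need not be locally finite. For an open set $N$ we write $\mu(N)$ for $\mu(1_N)$.
\end{df}

\section{Construction of filtered measures}

In this section we represent $S$ by a finitely additive set function which depends on a real parameter. The construction is modelled on Dobbertin's V-measures \cite{Dob}. The parameter compensates for the lack of exact refinement in $S$.

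\begin{df}
A {\it path} is a map $x:[-1,2]\to S$ such that $x(s)\ll x(t)$ whenever $s<t$. A finite sum of paths is a path. For paths $x,y$ and $\ep>0$, write $x\approx_\ep y$ if
\[
x(t)\le e^\ep y(t+\ep)\quad\text{and}\quad y(t)\le e^\ep x(t+\ep)\quad\text{whenever } t,\,t+\ep\in[-1,2].
\]
This relation is preserved by sums, and $x\approx_\ep y\approx_{\ep'}z$ implies $x\approx_{\ep+\ep'}z$.
\end{df}

\begin{lem}\label{Linterp}
Let $-1=t_0<t_1<\dots<t_N=2$, let $s_0\le s_1\le\dots\le s_N$ in $S$, and let $s_n'\ll s_n$. Then there is a path $x$ with $s_n'\le x(t_n)\le s_n$ for all $n$.
\end{lem}

\begin{proof}
Choose successively $u_0\ll u_1\ll\dots\ll u_N$ with $s_n'\le u_n\ll s_n$, and put $x(t_n)=u_n$. By repeated interpolation, extend $x$ to a $\ll$-increasing map on a countable dense subset of $[-1,2]$. At any other point $t$, let $x(t)$ be the supremum of the values at the points of this subset below $t$.
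\end{proof}

\begin{lem}\label{Lsplit}
Let $x$ be a path, let $b\in(-1,2)$ and $\ep>0$, and suppose that $x(b)\le y_1+\dots+y_l$. Then there are paths $x_1,\dots,x_l$ such that
\[
x\approx_\ep x_1+\dots+x_l\quad\text{and}\quad x_i(b)\le y_i,\quad i=1,2,\dots,l.
\]
\end{lem}

\begin{proof}
Choose $-1=t_0<\dots<t_N=2$ with mesh at most $\ep/2$ and with $b=t_p$ for some $p$. We will find $0=s_{0,i}\le s_{1,i}\le\dots\le s_{N,i}$ such that $s_{p,i}\le y_i$ and
\begin{equation}\label{split-1}
x(t_{n-1})\ll\sum_is_{n,i}\le e^\ep x(t_n),\quad n=1,2,\dots,N.
\end{equation}

Fix an integer $M\ge(2N+1)/\ep$ and points $t_{p-1}=r_0<r_1<\dots<r_M=b$. Put
\[
a^-=\frac1M\sum_{j=0}^{M-1}x(r_j),\qquad a=\frac1M\sum_{j=1}^{M}x(r_j),\qquad w=\frac1Mx(b).
\]
Then $x(t_{p-1})\le a^-\ll a\le x(b)$ and $a\le a^-+w$. By \eqref{Ref}, there are $s_{p,i}\le y_i$ such that $s:=\sum_is_{p,i}$ satisfies $a^-\ll s\le a$. This gives \eqref{split-1} for $n=p$.

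For $n=p-1,\dots,1$ in turn, apply \eqref{Ref} to $x(t_{n-1})\ll x(t_n)\le\sum_is_{n+1,i}$. We obtain $s_{n,i}\le s_{n+1,i}$ with $x(t_{n-1})\ll\sum_is_{n,i}\le x(t_n)$.

For $n>p$, (O5) provides $c_n$ with $a^-+c_n\le x(t_n)\le s+c_n$. If $p<n<N$, then $a^-+c_n\le a^-+w+c_{n+1}$. By \eqref{Canc}, $c_n\le c_{n+1}+w+\frac1Ma^-\le c_{n+1}+2w$. Hence $c_n+2nw$ increases with $n$. For $n>p$ put
\[
s_{n,1}=s_{p,1}+c_n+2nw\quad\text{and}\quad s_{n,i}=s_{p,i}\quad(i>1).
\]
Then
\[
x(t_n)\le\sum_is_{n,i}\le a^-+c_n+(2N+1)w\le(1+\ep)x(t_n),
\]
and \eqref{split-1} holds for all $n$.

Choose $s_{n,i}'\ll s_{n,i}$ with $x(t_{n-1})\le\sum_is_{n,i}'$ for $n\ge1$. By Lemma \ref{Linterp}, there are paths $x_i$ with $s_{n,i}'\le x_i(t_n)\le s_{n,i}$. Then $x_i(b)\le y_i$ and $x(t_{n-1})\le\sum_ix_i(t_n)\le e^\ep x(t_n)$. Every interval $[t,t+\ep]\subset[-1,2]$ contains two consecutive points $t_{n-1},t_n$. So $x\approx_\ep\sum_ix_i$.
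\end{proof}

\begin{df}\label{Dfm}
Let $X$ be a second countable, locally compact, totally disconnected Hausdorff space, let $\CO(X)$ be the (countable) set of its compact open subsets, and let $I\subset\R$ be an interval. A {\it filtered measure} on $X$ over $I$ is a map $m:\CO(X)\times I\to S$ satisfying the following conditions.
\begin{itemize}
\item[(M1)] For each $t$, $m(\cdot,t)$ is finitely additive and $m(\emptyset,t)=0$.
\item[(M2)] $m(C,s)\ll m(C,t)$ whenever $s<t$.
\item[(M3)] If $m(C,t)\le y_1+\dots+y_l$ and $s<t$, then $C$ is a disjoint union of (possibly empty) sets $C_1,\dots,C_l\in\CO(X)$ with $m(C_i,s)\le y_i$.
\end{itemize}
These conditions are preserved by restriction to a compact open subset and by an increasing affine change of the parameter.
\end{df}

\begin{lem}\label{Lsum}
Let $m_p$ be filtered measures on countably many spaces $X_p$, over the same interval, and let $w_p\in(0,\infty)$. Then $m(C,t)=\sum_pw_pm_p(C\cap X_p,t)$ is a filtered measure on the disjoint union of the $X_p$.
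\end{lem}

\begin{proof}
The sum is finite for each $C$, and only (M3) needs proof. Let $m(C,t)\le\sum_iy_i$ and $s<u<t$. By \eqref{Ref}, there are $h_{pi}$ with $w_pm_p(C\cap X_p,u)\le\sum_ih_{pi}$ and $\sum_ph_{pi}\le y_i$. Apply (M3) to each $m_p$, with the elements $w_p^{-1}h_{pi}$ and the times $s<u$, and take unions over $p$.
\end{proof}

\begin{thm}\label{Tfm}
There are a space $\Omega$ and a filtered measure $m$ on $\Omega$ over $(0,1)$ satisfying the following condition:
\begin{itemize}
\item[\rm (M4)] If $z'\ll z$ in $S$, there are $C\in\CO(\Omega)$ and rational numbers $s<t$ with $z'\le m(C,s)$ and $m(C,t)\le z$.
\end{itemize}
\end{thm}

\begin{proof}
By Lemma \ref{Lsum} and the countability of $\mathcal B$, it is enough to treat one pair $z'\ll z$. Choose a rational $\ep\in(0,1/3)$ with $z'\ll e^{-3\ep}z$. By Lemma \ref{Linterp}, there is a path $x$ with $z'\le x(t)\le e^{-3\ep}z$ for all $t$. Put $\dt_n=2^{-n}\ep$ and $\ep_n=\dt_n-\dt_{n+1}$.

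We construct a rooted tree with finite levels $V_0,V_1,\dots$, whose vertices are finite sequences of positive integers, and a path $x_v$ for each vertex $v$. The root carries $x$. Each $v\in V_n$ will have at least one child, and
\begin{equation}\label{fm-1}
x_v\approx_{\ep_n}\sum\{x_w: w\text{ is a child of }v\}.
\end{equation}
The space $\Omega$ will be the compact space of infinite branches. For a clopen set $C$ which is a union of cylinders of level $n$, write $x^n_C$ for the sum of the corresponding paths $x_v$.

A {\it task} consists of a finite set $P$ of sequences of a common length, a rational number $b\in(0,1)$, and elements $y_1,\dots,y_l\in\mathcal B$. List the tasks so that each occurs infinitely often. Suppose that $V_n$ has been constructed, and consider the $n$-th task. Call it {\it active} if $P\subset V_j$ for some $j\le n$ and the union $C$ of the cylinders over $P$ satisfies $x^n_C(b)\le\sum_iy_i$. In this case \eqref{Ref} provides $h_{vi}$, for the vertices $v\in V_n$ which lie in $C$, with
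\[
x_v(b-\ep_n)\le\sum_ih_{vi}\quad\text{and}\quad\sum_vh_{vi}\le y_i.
\]
By Lemma \ref{Lsplit}, we can give each such $v$ children $(v,1),\dots,(v,l)$ so that \eqref{fm-1} holds and $x_{(v,i)}(b-\ep_n)\le h_{vi}$. Thus $C$ is partitioned into clopen sets $C_i$ with
\begin{equation}\label{fm-2}
x^{n+1}_{C_i}(b-\ep_n)\le y_i.
\end{equation}
Every other vertex of $V_n$ (every vertex, if the task is not active) gets a single child with the same path. This completes the construction.

By \eqref{fm-1}, the sequence $e^{-\dt_n}x^n_C(t-\dt_n)$, defined for large $n$, is increasing. For $t\in(0,1)$, let $m(C,t)$ be $e^t$ times its supremum. Then (M1) holds and, again by \eqref{fm-1},
\begin{equation}\label{fm-3}
e^{t-\dt_n}x^n_C(t-\dt_n)\le m(C,t)\le e^{t+\dt_n}x^n_C(t+\dt_n)
\end{equation}
whenever $x^n_C$ is defined. Taking $2\dt_n<t-s$ gives (M2). Taking $n=0$ gives $z'\le m(\Omega,\ep)$ and $m(\Omega,2\ep)\le z$.

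For (M3), let $m(C,t)\le\sum_iy_i$ and $s<t$. Choose a rational $b$ and a number $t'$ with $s<b<t'<t$. Since $m(C,t')\ll\sum_iy_i$, there are $y_i'\in\mathcal B$ with $y_i'\le e^{-b}y_i$ and $e^{-b}m(C,t')\le\sum_iy_i'$. For all large $n$, \eqref{fm-3} gives
\[
x^n_C(b)\le e^{-b}m(C,b+\dt_n)\le\sum_iy_i'.
\]
So the task given by $C$, $b$ and the $y_i'$ is active at some stage $n$ with $s+\dt_n\le b$. For the resulting partition, \eqref{fm-2} and \eqref{fm-3} give
\[
m(C_i,s)\le e^{s+\dt_{n+1}}x^{n+1}_{C_i}(s+\dt_{n+1})\le e^by_i'\le y_i.\qedhere
\]
\end{proof}

\section{An integral with values in $S$}

From now on, $\Omega$ and $m$ are as in Theorem \ref{Tfm}.

\begin{df}\label{DY}
Let $Y$ be the set of all $(\omega,t)\in\Omega\times(0,1)$ such that $m(C,t')\ne0$ for every $C\in\CO(\Omega)$ containing $\omega$ and every $t'\in(t,1)$. If $m(C,t')=0$, then $C\times(0,t')$ misses $Y$. So $Y$ is closed in $\Omega\times(0,1)$, and is a second countable locally compact Hausdorff space. If $(\omega,t)\in Y$ and $t<t'<1$, then $(\omega,t')\in Y$. By compactness and (M1),
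\begin{equation}\label{Y-1}
m(D,s)\ne0\quad\text{implies}\quad(D\times\{s\})\cap Y\ne\emptyset.
\end{equation}

A {\it cell} is a set $Q=D\times J$, where $D\in\CO(\Omega)$ and $J=(s,s')$ with $0<s<s'<1$ rational. Put $|J|=s'-s$ and $|Q|=|J|\,m(D,s)\in S$. We write $1_Q$ for the characteristic function of $Q\cap Y$. A {\it grid} is a finite family of disjoint cells.

For $F\in\Lsc(Y)$, let $F_Q$ be the infimum of $F$ on the compact set $\overline Q\cap Y$. (If this set is empty, then $F_Q=\infty$ and $|Q|=0$.) For a grid $\cG$ put $L(F,\cG)=\sum_{Q\in\cG}F_Q|Q|$. By (M1) and (M2), this sum increases when cells are added or subdivided. So the sums $L(F,\cG)$ form a countable directed family, and we may define
\[
\phi(F)=\sup_\cG L(F,\cG)\in S.
\]
\end{df}

\begin{lem}\label{Lphi}
\begin{enumerate}
\item The map $\phi:\Lsc(Y)\to S$ preserves $0$, order, addition, scalar multiples and suprema of increasing sequences.
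\item For a cell $Q=D\times J$, one has $\phi(1_Q)=\int_Jm(D,t)\,dt$.
\item If $z'\ll z$ in $S$, there is $F\in\Lsc(Y)$ with $z'\le\phi(F)\le z$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) It is clear that $\phi$ preserves $0$, order and scalar multiples, and that $\phi(F)+\phi(G)\le\phi(F+G)$. If $F_n$ increases to $F$, then $(F_n)_Q$ increases to $F_Q$, by compactness. So $\phi$ preserves suprema of increasing sequences.

Let $f,g\in C_c(Y)_+$ and $\ep>0$. Every grid can be subdivided so that $g$ varies by less than $\ep$ on the closure of each cell. Then $((f+g-\ep)_+)_Q\le f_Q+g_Q$. Hence $\phi((f+g-\ep)_+)\le\phi(f)+\phi(g)$. Letting $\ep\to0$ and passing to suprema, we see that $\phi$ is additive.

(2) It suffices to use grids whose cells are contained in $Q$ or disjoint from $Q$. A cell $Q'$ with $|Q'|\ne0$ meets $Y$, by \eqref{Y-1}. So the cells disjoint from $Q$ contribute nothing, and the others contribute at most the integral. Conversely, every lower Riemann sum of the increasing function $m(D,\cdot)$, over a compact subinterval of $J$ and with rational division points, is of the form $L(1_Q,\cG)$.

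(3) With $C,s,t$ as in (M4), take $F=(t-s)^{-1}1_{C\times(s,t)}$ and use (2).
\end{proof}

\begin{df}
A {\it step function} is a finite sum $h=\sum_p\alpha_p1_{Q_p}$, together with this presentation, where the $\alpha_p>0$ are rational and the $Q_p=C_p\times(a_p,b_p)$ are cells, not necessarily disjoint. For $0<\dt<1-\max_pb_p$, put
\[
\|h\|_\dt=\sum_p\alpha_p(b_p-a_p)\,m(C_p,b_p+\dt)\in S.
\]
By Lemma \ref{Lphi}, $\phi(h)\le\|h\|_\dt$.
\end{df}

\begin{lem}\label{Lmaj}
For any $f\in C_0(Y)_+$ and any $\ep>0$, there are a step function $h$ and a rational $\dt>0$ such that
\[
(f-\ep)_+\le h\quad\text{and}\quad\|h\|_\dt\ll\phi(f).
\]
In particular, $\phi((f-\ep)_+)\ll\phi(f)$.
\end{lem}

\begin{proof}
Replacing $f$ by $(f-\ep/2)_+$ and $\ep$ by $\ep/2$, we may assume that $f$ has compact support. Extend it to a positive function in $C_c(\Omega\times(0,1))$. Choose a finite disjoint family $\mathcal P\subset\CO(\Omega)$ and a rational $\Delta>0$ with the following two properties. The support of $f$ lies in $(\bigcup\mathcal P)\times[4\Delta,1-4\Delta]$, and $f$ varies by less than $\ep/4$ on $D\times I$ whenever $D\in\mathcal P$ and $I$ is an interval of length at most $3\Delta$.

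Consider the finitely many pairs $(D,j)$ for which the maximum $f_{D,j}$ of $f$ on $D\times[j\Delta,(j+1)\Delta]$ exceeds $\ep$. For each, choose a rational $\alpha_{D,j}\in[f_{D,j}-\ep,\,f_{D,j}-3\ep/4]$. Then $f\ge\alpha_{D,j}+\ep/2$ on the closure of the cell
\[
Q'_{D,j}=D\times((j+2)\Delta,(j+3)\Delta).
\]
Choose a rational $\eta\in(0,\Delta/2)$ with $(\Delta+2\eta)\alpha_{D,j}\le\Delta(\alpha_{D,j}+\ep/2)$ for all these pairs. Put $\dt=\Delta/2$ and
\[
h=\sum_{(D,j)}\alpha_{D,j}1_{D\times(j\Delta-\eta,\,(j+1)\Delta+\eta)}.
\]
Then $(f-\ep)_+\le h$. Since $(j+1)\Delta+\eta+\dt<(j+2)\Delta$, (M2) gives
\[
\|h\|_\dt\ll\sum_{(D,j)}(\alpha_{D,j}+\ep/2)\,|Q'_{D,j}|\le\phi(f).\qedhere
\]
\end{proof}

\section{An existence theorem for balanced kernels}

\begin{df}\label{Dker}
A {\it kernel} on a second countable locally compact Hausdorff space $Y$ is an operator $k:\Lsc(Y)\to\Lsc(Y)$ of the form
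\[
kF=\sum_{e}c_e\,1_{U_e}\cdot(F\circ g_e).
\]
Here the sum is countable, $c_e\in(0,\infty)$, the sets $U_e\subset Y$ are open, and the maps $g_e:U_e\to Y$ are continuous. Kernels preserve addition, order and suprema of increasing sequences. A kernel on the space $Y$ of Definition \ref{DY} is {\it balanced} if $\phi(kF)=\phi(F)$ for all $F$.
\end{df}

\begin{df}\label{Darrow}
An {\it arrow} $e$ consists of a cell $C_e\times I_e$, an open interval $J_e$ with rational endpoints in $(0,1)$, a continuous map $\gamma_e:C_e\to\Omega$, and a number $w_e\in(0,\infty)$. Let $t_e:J_e\to I_e$ be the increasing affine bijection. For a finite family $E$ of arrows, define the {\it load}
\[
\ell_E(D,t)=\sum_{e\in E,\ t\in J_e}w_e\,m(\gamma_e^{-1}(D),t_e(t)),\qquad D\in\CO(\Omega),\ t\in(0,1).
\]
It is additive in $D$. Call an interval {\it $E$-regular} if it contains no endpoint of any $J_e$, $e\in E$. On such an interval, $\ell_E(D,\cdot)$ is $\ll$-increasing.

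We say that $E$ is {\it admissible} if there are $\theta\in(0,1)$ and $\dt>0$ such that
\begin{equation}\label{adm}
\ell_E(D,t')\le\theta\,m(D,t)
\end{equation}
for all $D\in\CO(\Omega)$ and all $E$-regular intervals $[t,t']$ with $0\le t'-t\le\dt$.

Let $E$ be admissible and $e\in E$. Put $U_e=(C_e\times I_e)\cap Y$ and $g_e(\omega,t)=(\gamma_e(\omega),t_e^{-1}(t))$. Then $g_e(U_e)\subset Y$. Indeed, let $(\omega,t)\in U_e$ and $\gamma_e(\omega)\in D$. For all $u\in J_e$ with $u>t_e^{-1}(t)$ we have $\ell_E(D,u)\neq0$. By \eqref{adm}, $m(D,u)\ne0$ for all but finitely many of these $u$, and hence for all $u>t_e^{-1}(t)$. So we may define the kernel
\[
k_EF=\sum_{e\in E}w_e\frac{|J_e|}{|I_e|}\,1_{U_e}\cdot(F\circ g_e).
\]
\end{df}

\begin{lem}\label{Lsub}
Let $E$ be admissible. Then $\phi(k_E1_{D\times J})=\int_J\ell_E(D,t)\,dt$ for every cell $D\times J$, and $\phi(k_EF)\le\phi(F)$ for every $F\in\Lsc(Y)$.
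\end{lem}

\begin{proof}
The function $1_{U_e}\cdot(1_{D\times J}\circ g_e)$ is the characteristic function of $\gamma_e^{-1}(D)\times t_e(J\cap J_e)$. So the formula follows from Lemma \ref{Lphi} by a change of variable. By \eqref{adm}, $\phi(k_Eh)\le\phi(h)$ for every step function $h$. With $f$, $\ep$ and $h$ as in Lemma \ref{Lmaj}, we get $\phi(k_E(f-\ep)_+)\le\phi(h)\le\phi(f)$. Now take suprema.
\end{proof}

The next lemma produces a continuous map which fits into the room left by a given load.

\begin{lem}\label{Lmap}
Let $n$ be a filtered measure over $[0,1]$ on a compact space $X$, and let $D\in\CO(\Omega)$. Let $\kappa:\CO(D)\to S$ and $\ell:\CO(D)\times[0,1]\to S$, where $\kappa$ is finitely additive and $\ell$ satisfies {\rm (M1)} and {\rm (M2)}. Suppose that
\[
\ell(D',1)\le\kappa(D')\ \text{ for all }D'\in\CO(D),\qquad n(X,1)+\ell(D,1)\le\kappa(D),
\]
and that $D\neq\emptyset$. Then, for any $R>1$, there is a continuous map $\gamma:X\to D$ such that
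\[
n(\gamma^{-1}(D'),0)+\ell(D',0)\le R\,\kappa(D')\quad\text{for all }D'\in\CO(D).
\]
\end{lem}

\begin{proof}
Choose $1=u_0>u_1>\dots>0$ and $1=R_0<R_1<\dots<R$. Let $\mathcal P_0=\{D\},\mathcal P_1,\dots$ be partitions of $D$ into non-empty clopen sets, each refining the previous one, with diameters tending to $0$. We construct compatible clopen partitions $\{X_P:P\in\mathcal P_j\}$ of $X$, with empty parts allowed, such that
\begin{equation}\label{map-1}
n(X_P,u_j)+\ell(P,u_j)\le R_j\kappa(P)\quad\text{for all }P\in\mathcal P_j.
\end{equation}
Start with $X_D=X$. Suppose that \eqref{map-1} holds for $P\in\mathcal P_j$, and let $P_1,\dots,P_l$ be the members of $\mathcal P_{j+1}$ inside $P$. By (O5), there are $c_i$ with
\[
\ell(P_i,u_{j+1})+c_i\le R_j\kappa(P_i)\le\ell(P_i,u_j)+c_i.
\]
Adding the second inequalities, we get $n(X_P,u_j)+\ell(P,u_j)\le\sum_ic_i+\ell(P,u_j)$. Put $\ep=R_{j+1}-R_j$. By \eqref{Canc},
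\[
n(X_P,u_j)\le\sum_i\big(c_i+\ep\,\ell(P_i,u_j)\big)\le\sum_i\big(c_i+\ep\,\kappa(P_i)\big).
\]
By (M3), $X_P$ is a disjoint union of clopen sets $X_{P_i}$ with $n(X_{P_i},u_{j+1})\le c_i+\ep\kappa(P_i)$. This gives \eqref{map-1} for $P_i$.

There is a unique map $\gamma:X\to D$ with $\gamma^{-1}(P)=X_P$ for all $P\in\bigcup_j\mathcal P_j$, and it is continuous. Every clopen subset of $D$ is a union of members of some $\mathcal P_j$. So the conclusion follows from \eqref{map-1} by additivity.
\end{proof}

\begin{lem}\label{Lfill}
Let $E$ be admissible, let $Q=D\times J$ be a cell, and let $z\ll|Q|$. Then there is an admissible family $E'\supset E$ with $z\le\phi(k_{E'}1_Q)$.
\end{lem}

\begin{proof}
We may assume that $D\ne\emptyset$. Let $\theta$ and $\dt$ be as in \eqref{adm}. Choose $\eta\in[\theta,1)$ with $z\ll\eta^2|Q|$, and $R>1$ with $R\eta<1$. For a sufficiently small rational $\Delta\in(0,\dt/2]$, there are finitely many disjoint intervals $J_i=(s_i,s_i+\Delta)$, with $s_i$ rational and of total length at least $\eta|J|$, such that each $[s_i,s_i+3\Delta]$ is $E$-regular and contained in $J$. Put
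\[
\kappa_i(D')=\eta\,m(D',s_i),\qquad\ell_i(D',u)=\ell_E(D',s_i+\Delta+u\Delta/2)\quad(0\le u\le1).
\]
By \eqref{adm}, $\ell_i(D',1)\ll\ell_E(D',s_i+2\Delta)\le\kappa_i(D')$ for all $D'$. By (O5), there are $z_i\in S$ with
\begin{equation}\label{fill-1}
\ell_i(D,1)+z_i\le\kappa_i(D)\le\ell_E(D,s_i+2\Delta)+z_i.
\end{equation}
The intervals $J_i+2\Delta$ are disjoint and lie in $J$. So Lemma \ref{Lsub} gives $\Delta\sum_i\ell_E(D,s_i+2\Delta)\le\phi(k_E1_Q)$. Therefore
\[
z\ll\eta^2|Q|\le\Delta\sum_i\kappa_i(D)\le\phi(k_E1_Q)+\Delta\sum_iz_i.
\]
Choose $z_i'\ll z_i$ such that
\begin{equation}\label{fill-2}
z\le\phi(k_E1_Q)+\Delta\sum_iz_i'.
\end{equation}

By (M4), there are $C_i\in\CO(\Omega)$ and rational numbers $a_i<b_i<b_i'$ with $z_i'\le m(C_i,a_i)$ and $m(C_i,b_i')\le z_i$. Apply Lemma \ref{Lmap} to $\kappa_i$, $\ell_i$ and the filtered measure $(C,u)\mapsto m(C,b_i+u(b_i'-b_i))$ on $C_i$. Its hypotheses hold by \eqref{fill-1}. We obtain continuous maps $\gamma_i:C_i\to D$ with
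\begin{equation}\label{fill-3}
m(\gamma_i^{-1}(D'),b_i)+\ell_E(D',s_i+\Delta)\le R\eta\,m(D',s_i)
\end{equation}
for all $D'\in\CO(D)$. By \eqref{adm}, this also holds when $D'\in\CO(\Omega)$ is disjoint from $D$. So it holds for all $D'\in\CO(\Omega)$.

Let $E'$ consist of $E$ and, for each $i$, the arrow given by the cell $C_i\times(a_i,b_i)$, the interval $J_i$, the map $\gamma_i$ and the weight $1$. An $E'$-regular interval $[t,t']$ either lies in one $J_i$ or misses all of them. In the first case, $\ell_{E'}(D',t')\le R\eta\,m(D',t)$ by \eqref{fill-3}. In the second, $\ell_{E'}(D',t')=\ell_E(D',t')$. So $E'$ is admissible, with the constants $R\eta$ and $\dt$. Finally, by Lemma \ref{Lsub} and \eqref{fill-2},
\[
\phi(k_{E'}1_Q)\ge\phi(k_E1_Q)+\Delta\sum_im(C_i,a_i)\ge z.\qedhere
\]
\end{proof}

\begin{thm}\label{Ttrans}
Let $h$ be a step function and let $G\in\Lsc(Y)$. Suppose that $\|h\|_\dt\ll\phi(G)$ for some $\dt>0$. Then there is a balanced kernel $j$ such that $h\le jG$.
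\end{thm}

\begin{proof}
We first find an admissible family $E_0$ with $h\le k_{E_0}G$. Write $h=\sum_p\alpha_p1_{C_p\times I_p}$ with $I_p=(a_p,b_p)$. If $\|h\|_\dt=0$, then $h=0$ on $Y$, and we take $E_0=\emptyset$. Otherwise, by the definition of $\phi$, there are $\theta\in(0,1)$, a grid of non-empty cells $Q_q=D_q\times J_q$ with $J_q=(s_q,s_q')$, and finite numbers $0<\beta_q\le G_{Q_q}$, such that
\[
\|h\|_\dt\le\theta\sum_q\beta_q|J_q|\,m(D_q,s_q).
\]
Let $X$ be the disjoint union of the $C_p$. By Lemma \ref{Lsum},
\[
n(C,u)=\sum_p\alpha_p|I_p|\,m(C\cap C_p,b_p+u)
\]
is a filtered measure on $X$ over $[0,\dt]$, and $n(X,\dt)=\|h\|_\dt$. By (M3), $X$ is a disjoint union of clopen sets $X_q$ with $n(X_q,\dt/2)\le\theta\beta_q|J_q|\,m(D_q,s_q)$. Fix $\theta'\in(\theta,1)$. By Lemma \ref{Lmap}, with $\ell=0$ and the interval $[0,\dt/2]$ rescaled, there are continuous maps $\gamma_q:X_q\to D_q$ with
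\begin{equation}\label{trans-1}
n(\gamma_q^{-1}(D'),0)\le\theta'\beta_q|J_q|\,m(D',s_q)\quad\text{for all }D'\in\CO(D_q).
\end{equation}
For each pair $(p,q)$, take the arrow given by the cell $(C_p\cap X_q)\times I_p$, the interval $J_q$, the map $\gamma_q$ and the weight $\alpha_p|I_p|/(\beta_q|J_q|)$. Let $E_0$ be this family.

Let $[t,t']$ be $E_0$-regular. The sets $D_q$ with $t'\in J_q$ are disjoint, and $s_q<t$ for these $q$. So, by \eqref{trans-1},
\[
\ell_{E_0}(D,t')\le\theta'\sum_{q:\,t'\in J_q}m(D\cap D_q,s_q)\le\theta'm(D,t).
\]
Thus $E_0$ is admissible. The arrow $(p,q)$ has coefficient $\alpha_p/\beta_q$ in $k_{E_0}$, and it maps into $Q_q\cap Y$, where $G\ge\beta_q$. Hence $h\le k_{E_0}G$.

Now list all pairs $(Q,z)$, where $Q$ is a cell, $z\in\mathcal B$ and $z\ll|Q|$. Applying Lemma \ref{Lfill} to them in turn, we obtain admissible families $E_0\subset E_1\subset\cdots$. Define the kernel $j$ by $jF=\sup_nk_{E_n}F$. Then $h\le jG$, and $\phi(jF)\le\phi(F)$ by Lemma \ref{Lsub}. Moreover, $\phi(j1_Q)\ge|Q|$ for every cell $Q$. For any grid $\cG$ we have $F\ge\sum_{Q\in\cG}F_Q1_Q$, and so $\phi(jF)\ge L(F,\cG)$. Therefore $j$ is balanced.
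\end{proof}

\section{Subinvariant measures}

A measure $\mu$ on $Y$ is {\it $k$-subinvariant} if $\mu(kF)\le\mu(F)$ for all $F\in\Lsc(Y)$. In this section all the relations of $S$ are encoded in this one inequality. The idea of meeting countably many requirements with a single convex combination, chosen inductively, is taken from Kaimanovich and Vershik \cite{KV}; see also \cite{HaK}.

\begin{thm}\label{Tker}
There is a kernel $k$ on $Y$, of the form $\frac12\id+k'$ for a kernel $k'$, such that $\lambda\mapsto\lambda\circ\phi$ is an isomorphism of topological cones from $F(S)$ onto the set of $k$-subinvariant elements of $T(C_0(Y))$.
\end{thm}

\begin{proof}
Consider the triples $(h,\dt,g)$, where $h$ is a step function, $\dt>0$ is rational, $g\in\mathcal D$ (see Definition \ref{DLsc}), and $\|h\|_\dt\ll\phi(g)$. List them as $(h_n,\dt_n,g_n)$, $n\ge1$, so that each occurs infinitely often. Put $t_n=1/(n+2)!$ and $c_n=t_{n-1}-t_n$.

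We construct kernels $K_n$ with $\phi\circ K_n=(1-t_n)\phi$, starting from $K_0=\frac12\id$. Given $K_{n-1}$, put
\[
G_n=t_{n-1}\sum_{N=0}^\infty K_{n-1}^Ng_n.
\]
Summing a geometric series, we get $\phi(G_n)=\phi(g_n)$. By Theorem \ref{Ttrans}, there is a balanced kernel $j_n$ with $h_n\le j_nG_n$. Put $K_n=K_{n-1}+c_nj_n$. Finally, let
\[
k=\tfrac12\id+\sum_{n=1}^\infty c_nj_n.
\]
This kernel is balanced. So $\lambda\circ\phi$ is a $k$-subinvariant measure for every $\lambda\in F(S)$.

Conversely, let $\mu$ be $k$-subinvariant. Then $\mu(F)\ge c_n\mu(j_nF)+\mu(K_{n-1}F)$ for all $F$. Applying this to $F=g_n,\ K_{n-1}g_n,\ K_{n-1}^2g_n,\dots$ in turn, we obtain
\[
\mu(g_n)\ge c_n\sum_{N=0}^\infty\mu(j_nK_{n-1}^Ng_n)=\frac{c_n}{t_{n-1}}\,\mu(j_nG_n)\ge\Big(1-\frac1{n+2}\Big)\mu(h_n).
\]
Each triple occurs infinitely often, so $\mu(h)\le\mu(g)$ for every triple $(h,\dt,g)$.

We claim that
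\begin{equation}\label{ker-1}
\phi(F)\le\phi(G)\quad\text{implies}\quad\mu(F)\le\mu(G)\qquad(F,G\in\Lsc(Y)).
\end{equation}
Let $f\in C_c(Y)_+$ with $f\le F$, let $\ep>0$, and take $h$ and $\dt$ from Lemma \ref{Lmaj}. Then $\|h\|_\dt\ll\phi(G)$. So $\|h\|_\dt\ll\phi(g)$ for some $g\in\mathcal D$ with $g\le G$. Hence $\mu((f-\ep)_+)\le\mu(h)\le\mu(g)\le\mu(G)$. Taking suprema proves the claim.

For $x\in S$, define
\[
\lambda(x)=\sup\{\mu(F):F\in\Lsc(Y),\ \phi(F)\ll x\}.
\]
This map preserves order and suprema of increasing sequences, and $\lambda(x)+\lambda(y)\le\lambda(x+y)$. By \eqref{ker-1}, $\lambda(0)=0$. Suppose that $\phi(F)\ll x+y$. By Lemma \ref{Lphi}(3), there are $F_1,F_2$ with $\phi(F_1)\ll x$, $\phi(F_2)\ll y$ and $\phi(F)\le\phi(F_1+F_2)$. By \eqref{ker-1}, $\mu(F)\le\lambda(x)+\lambda(y)$. Thus $\lambda\in F(S)$. For $G\in\Lsc(Y)$, we have $\lambda(\phi(G))\le\mu(G)$ by \eqref{ker-1}, and $\lambda(\phi(G))\ge\mu(G)$ by the last assertion of Lemma \ref{Lmaj}. So $\mu=\lambda\circ\phi$.

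The map $\lambda\mapsto\lambda\circ\phi$ is additive and homogeneous. It is injective by Lemma \ref{Lphi}(3). It is continuous because $\phi((f-\ep)_+)\ll\phi(f)$ for $f\in C_0(Y)_+$. Since $F(S)$ is compact and $T(C_0(Y))$ is Hausdorff, it is a homeomorphism onto its image.
\end{proof}

\section{Traces on Toeplitz algebras}

In this section $Y$ is any second countable locally compact Hausdorff space, and $k=\frac12\id+k'$ for a kernel $k'$ on $Y$.

Algebras of correspondences were used to realize ideal lattices in \cite{HK}, and infinite multiplicity was used to remove unwanted ideals in \cite{Kum}. The relation between traces and subinvariance, and the Fock space weights in Lemma \ref{Lexist}, come from \cite{LN}. We need traces which may be infinite on part of the algebra, so we give the proofs.

\begin{df}\label{DA}
Every positive number is a countable sum of terms $2^{-n}$ with $n\ge1$, repetitions being allowed. So we may write
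\[
kF=\sum_{e\in E}2^{-n_e}1_{U_e}\cdot(F\circ g_e),\qquad n_e\ge1,
\]
where $E$ is countable and, for infinitely many $e$, one has $U_e=Y$ and $g_e=\id$.

Let $M=\bigotimes_{i\ge1}M_2$, with tracial state $\tr$. Define $\rho:M\to M$ by $\rho(x)=e_{11}\otimes x$, and put $p_n=\rho^n(1)$. Then $\tr\circ\rho=\frac12\tr$. Let $B=C_0(Y,M)$, and identify $C_0(Y)$ with $C_0(Y)\otimes1$. The closed right ideal $\cE_e=C_0(U_e,p_{n_e}M)$ of $B$ is a $C^*$-correspondence over $B$, with the left action
\[
(b\xi)(y)=\rho^{n_e}(b(g_e(y)))\,\xi(y).
\]
Put $\cE=\bigoplus_e\cE_e$. Let $A=A(Y,k)$ be the Toeplitz algebra of $\cE$ (see \cite{Pim}).

For a word $\pi=e_1\cdots e_l$ in $E$, put $|\pi|=l$, $n_\pi=\sum_in_{e_i}$ and $g_\pi=g_{e_1}\circ\dots\circ g_{e_l}$, and let $U_\pi$ be the natural domain of $g_\pi$. For the empty word, $n_\pi=0$ and $g_\pi=\id_Y$. Then
\[
k^lF=\sum_{|\pi|=l}2^{-n_\pi}1_{U_\pi}\cdot(F\circ g_\pi).
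\]
The Fock module of $\cE$ is $\bigoplus_\pi\cE_\pi$, where $\cE_\pi=C_0(U_\pi,p_{n_\pi}M)$. For $\xi\in\cE_\pi$, the creation operator $T_\xi$ maps $\cE_\sigma$ to $\cE_{\pi\sigma}$ by
\begin{equation}\label{A-1}
(T_\xi\zeta)(y)=\rho^{n_\sigma}(\xi(g_\sigma(y)))\,\zeta(y).
\end{equation}
For the empty word $\pi$, this is the action of $B$. The algebra $A$ is the closed span of the operators $T_\xi T_\eta^*$, with $\xi\in\cE_\pi$ and $\eta\in\cE_{\pi'}$.

Each $a\in A$ acts on the fibre of the Fock module at $y\in Y$. Its matrix entries $a_{\pi'\pi}(y)\in p_{n_{\pi'}}Mp_{n_\pi}$ are continuous functions on $U_\pi\cap U_{\pi'}$. We set them equal to $0$ elsewhere.

For an open set $N\subset Y$, let $H_N$ be the hereditary $C^*$-subalgebra of $A$ generated by $C_0(N,M)$. It is the closed span of the elements
\begin{equation}\label{A-2}
T_\xi T_\eta^*,\qquad\xi\in C_c(g_\pi^{-1}(N),p_{n_\pi}M),\quad\eta\in C_c(g_{\pi'}^{-1}(N),p_{n_{\pi'}}M).
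\end{equation}
\end{df}

We will use Theorem 3.1 of \cite{FR}. It says that a Toeplitz representation $\psi$ of a direct sum $\bigoplus_eX_e$ of correspondences, on a Hilbert space $\mathcal H$, is faithful on the Toeplitz algebra if the following condition holds: for every finite set $E_0$ of indices, the coefficient algebra acts faithfully on the orthogonal complement of $\psi(\bigoplus_{e\in E_0}X_e)\mathcal H$.

\begin{lem}\label{Lideal}
The algebra $A$ is separable and amenable. Every ideal $J$ of $A$ is generated by $J\cap B$. All ideals and quotients of $A$ satisfy the UCT.
\end{lem}

\begin{proof}
Since $B$ is amenable, so is $A$ (Theorem 7.2 of \cite{Kat}). Let $J$ be a proper ideal, and write $I=J\cap B=C_0(V,M)$ with $V$ open. For $b\in I$ and $\xi\in\cE$, we have $\langle b\xi,b\xi\rangle=T_\xi^*b^*bT_\xi\in I$. So $I\cE\subset\cE I$, and $\cE/\cE I$ is a correspondence over $B/I$. Let $\langle I\rangle$ be the ideal of $A$ generated by $I$. There are canonical surjections
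\[
\mathcal T(\cE/\cE I)\to A/\langle I\rangle\to A/J,
\]
where $\mathcal T$ denotes the Toeplitz algebra.

Represent $A/J$ faithfully on $\mathcal H$. Given a finite set $E_0\subset E$, choose $e\notin E_0$ with $U_e=Y$ and $g_e=\id$. The ranges of the operators $T_\xi$, $\xi\in\cE_e$, are orthogonal to those which come from $E_0$. If $b\in B$ annihilates these ranges, then $\langle b\xi,b\xi\rangle\in I$ for all $\xi\in\cE_e$. As $\rho$ is injective, $b\in I$. By the theorem quoted above, the composition of the two surjections is injective. Hence $J=\langle I\rangle$ and $A/J\cong\mathcal T(\cE/\cE I)$.

By Theorem 4.4 of \cite{Pim}, $A/J$ is $KK$-equivalent to $C_0(Y\setminus V,M)$, so it satisfies the UCT. This includes the case $J=0$. Since $A$ is amenable, $J$ satisfies the UCT as well.
\end{proof}

For a measure $\mu$ on $Y$, let $V_\mu$ be the union of the open sets of finite measure. On $V_\mu$, $\mu$ is given by a Radon measure. If $F\in\Lsc(Y)$ is non-zero at some point outside $V_\mu$, then $\mu(F)=\infty$. If $\mu$ is $k$-subinvariant, then $\mu(g_e^{-1}(N))\le2^{n_e}\mu(N)$ for all open $N$, and so
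\begin{equation}\label{A-3}
g_\pi^{-1}(V_\mu)\subset V_\mu\quad\text{for every word }\pi.
\end{equation}

\begin{lem}\label{Luniq}
Let $\tau\in T(A)$, and let $\mu$ be its restriction to $C_0(Y)$. Then $\mu$ is $k$-subinvariant, and $\tau$ is determined by $\mu$.
\end{lem}

\begin{proof}
Let $f\in C_0(Y)_+$. For finitely many $e$, choose $\chi_e\in C_c(U_e)$ with $0\le\chi_e\le1$, and put $\xi_e=\chi_e\otimes p_{n_e}$. Then $\sum_eT_{\xi_e}T_{\xi_e}^*\le1$. So
\[
\mu(f)\ge\sum_e\tau(f^{1/2}T_{\xi_e}T_{\xi_e}^*f^{1/2})=\sum_e\tau(\langle\xi_e,f\xi_e\rangle)=\sum_e2^{-n_e}\mu(\chi_e^2\cdot(f\circ g_e)).
\]
The last equality holds because $p_n$ is one of $2^n$ equivalent projections with sum $1$. Taking suprema, we see that $\mu$ is $k$-subinvariant.

Put $V=V_\mu$. By (T1), $J_\tau\cap B=C_0(V,M)$. By Lemma \ref{Lideal}, $J_\tau$ is the closure of the directed union of the ideals generated by the $H_N$, where $N$ is open and has compact closure in $V$. Outside $J_\tau$, the trace $\tau$ is infinite. By lower semicontinuity and (T2), it is therefore enough to show that $\mu$ determines $\tau|_{H_N}$ for each such $N$. This restriction is bounded, since some $\chi\in C_c(V)_+$ acts as a unit on $H_N$. We show that, for the elements \eqref{A-2},
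\begin{equation}\label{uniq-1}
\tau(T_\xi T_\eta^*)=\int\tr(\xi\eta^*)\,d\mu\ \text{ if }\pi=\pi',\qquad\tau(T_\xi T_\eta^*)=0\ \text{ if }\pi\ne\pi'.
\end{equation}

By \eqref{A-3}, the supports of $\xi$ and $\eta$ lie in $V$. After enlarging $N$, we may assume that $T_\xi,T_\eta\in H_N$. Then $\tau(T_\xi T_\eta^*)=\tau(T_\eta^*T_\xi)$. If $\pi=\pi'$, then $T_\eta^*T_\xi=\eta^*\xi\in C_c(V,M)$, and \eqref{uniq-1} follows from the uniqueness of the trace on $M$. If $\pi\ne\pi'$, then $T_\eta^*T_\xi$ is $0$, or $T_\zeta$, or $T_\zeta^*$, where $\zeta\in\cE_\sigma$ for a non-empty word $\sigma$ and $T_\zeta\in H_N$.

It remains to show that $\tau(T_\zeta)=0$. Put $n=n_\sigma\ge1$. By linearity and continuity, we may assume that $\zeta=\chi\otimes x$, where $\chi\in C_c(N\cap g_\sigma^{-1}(N))$ and $x\in p_nM$ lies in the first $l$ tensor factors, for some $l\ge n$. The algebra $M$ sits unitally in the multiplier algebra of $H_N$. The bounded trace $\tau|_{H_N}$ extends to a trace $\bar\tau$ on this multiplier algebra. For $L>l$, let $q$ run over the $2^L$ minimal diagonal projections of the first $L$ factors. These are indexed by words $q_1\cdots q_L$ in $\{1,2\}$. Then
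\[
\tau(T_\zeta)=\sum_q\tau(qT_\zeta q),\qquad qT_\zeta q=T_{\chi\otimes\rho^n(q)xq}.
\]
If $\rho^n(q)xq\ne0$, then $q_i=q_{i-n}$ for $l<i\le L$. So at most $2^l$ terms are non-zero. Each has modulus at most $\|\zeta\|\bar\tau(q)=2^{-L}\|\zeta\|\bar\tau(1)$. Letting $L\to\infty$ gives $\tau(T_\zeta)=0$.
\end{proof}

\begin{lem}\label{Lexist}
Every $k$-subinvariant $\mu\in T(C_0(Y))$ extends to an element of $T(A)$.
\end{lem}

\begin{proof}
Put $V=V_\mu$. On $V$, $\mu\circ k$ is a Radon measure dominated by $\mu$. So, for $0<r<1$, $\nu_r=\mu-r\,\mu\circ k$ is a positive Radon measure on $V$. Let $F\in\Lsc(Y)$ with $\mu(F)<\infty$. Then $\mu(k^lF)\le\mu(F)$, and each $k^lF$ vanishes outside $V$. A telescoping sum gives
\begin{equation}\label{ex-1}
\sum_{l=0}^\infty r^l\int_Vk^lF\,d\nu_r=\mu(F).
\end{equation}

Let $N$ be open with compact closure in $V$. For $a\in(H_N)_+$, put
\[
\psi_r(a)=\sum_\pi r^{|\pi|}\int_V\tr(a_{\pi\pi}(y))\,d\nu_r(y).
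\]
Since $a_{\pi\pi}$ vanishes outside $g_\pi^{-1}(N)$, \eqref{ex-1} with $F=1_N$ shows that $\psi_r(a)\le\|a\|\mu(N)$. So $\psi_r$ extends to a positive linear functional on $H_N$ of norm at most $\mu(N)$.

Consider an element as in \eqref{A-2}. If $\pi\ne\pi'$, it has no diagonal entries. If $\pi=\pi'$, then by \eqref{A-1} its diagonal entries are $\rho^{n_\sigma}((\xi\eta^*)\circ g_\sigma)$, at the words $\pi\sigma$. The function $\tr(\xi\eta^*)$ lies in $C_c(V)$, by \eqref{A-3}. So \eqref{ex-1} gives
\[
\psi_r(T_\xi T_\eta^*)=r^{|\pi|}\int\tr(\xi\eta^*)\,d\mu.
\]
It follows that, as $r\to1$, $\psi_r$ converges pointwise to a bounded positive functional $\tau_N$ on $H_N$ which satisfies \eqref{uniq-1}. In particular, $\tau_N=\mu$ on $C_0(N)$.

Say that $a$ has degree $d$ if it is a linear combination of elements \eqref{A-2} with $|\pi|-|\pi'|=d$. For such an $a$, the entry $a_{\sigma'\sigma}$ vanishes unless $|\sigma'|=|\sigma|+d$. Therefore
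\[
\psi_r(aa^*)=\sum_{\sigma,\sigma'}r^{|\sigma'|}\int_V\tr(a_{\sigma'\sigma}a_{\sigma'\sigma}^*)\,d\nu_r=r^d\,\psi_r(a^*a),
\]
and $\tau_N(aa^*)=\tau_N(a^*a)$. If $a$ and $b$ have different degrees, then $a^*b$ and $ab^*$ have no diagonal entries. Hence $\tau_N(aa^*)=\tau_N(a^*a)$ for all $a$ in a dense subspace of $H_N$, and $\tau_N$ is a trace. Extend it to an element of $T(A)$, by (T2).

Let $N$ run through an increasing sequence of such open sets with union $V$ (all empty, if $V$ is empty). Let $\tau'$ be a cluster point of the corresponding traces in the compact space $T(A)$. By the definition of the topology, $\tau'=\mu$ on each $C_0(N)_+$, and hence on $C_0(V)_+$.

Let $J$ be the ideal of those $a\in A$ which act as $0$ on the fibres at all points of $Y\setminus V$. By \eqref{A-3}, $J\cap C_0(Y)=C_0(V)$. Then $\tau=\tau'+\tau_J$ agrees with $\mu$ on $C_0(V)_+$ and is infinite on the rest of $C_0(Y)_+$. So $\tau$ extends $\mu$.
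\end{proof}

\begin{thm}\label{TToep}
Restriction to $C_0(Y)$ is an isomorphism of topological cones from $T(A(Y,k))$ onto the set of $k$-subinvariant elements of $T(C_0(Y))$.
\end{thm}

\begin{proof}
By Lemmas \ref{Luniq} and \ref{Lexist}, it is a bijection onto this set. It is additive, homogeneous and continuous. Its domain is compact, and $T(C_0(Y))$ is Hausdorff.
\end{proof}

\section{The general range theorem}

\begin{thm}\label{Main}
For a topological cone $C$, the following are equivalent:
\begin{enumerate}
\item $C\cong T(A)$ for a separable amenable \CA\ $A$;
\item $C\cong T(A)$ for a separable amenable \CA\ $A$ all of whose ideals and quotients satisfy the UCT;
\item $C\cong QT(B)$ for a separable \CA\ $B$;
\item $C\cong F(S_0)$ for a countably based $\Cu$-semigroup $S_0$ which satisfies {\rm (O5)} and {\rm (O6)}.
\end{enumerate}
\end{thm}

\begin{proof}
It is clear that (2) implies (1). The facts recalled in Definition \ref{DCu} show that (1) implies (3) and that (3) implies (4).

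Assume (4), and put $S=(S_0)_\R$. Let $Y$ and $k$ be given by Definition \ref{DY} and Theorem \ref{Tker}, and put $A=A(Y,k)$. By Theorems \ref{TToep}, \ref{Tker} and \ref{Rob},
\[
T(A)\cong\{\mu\in T(C_0(Y)):\mu\text{ is }k\text{-subinvariant}\}\cong F(S)\cong F(S_0).
\]
By Lemma \ref{Lideal}, $A$ has the other properties in (2).
\end{proof}

\begin{cor}\label{CCu}
For a $\Cu$-semigroup $S$, the following are equivalent:
\begin{enumerate}
\item $S\cong\Cu(A\otimes\cW)$ for a separable amenable \CA\ $A$;
\item $S\cong\Cu(B\otimes\cW)$ for a separable \CA\ $B$;
\item $S$ is countably based, satisfies {\rm (O5)} and {\rm (O6)}, and has real multiplication.
\end{enumerate}
\end{cor}

\begin{proof}
Clearly (1) implies (2). By Definition \ref{DCu} and Theorem \ref{Rob}, (2) implies (3). Assume (3). By Theorem \ref{Main}, there is a separable amenable $A$ with $F(\Cu(A))\cong T(A)\cong F(S)$. By Theorem \ref{Rob}, $\Cu(A\otimes\cW)\cong\Cu(A)_\R\cong S_\R\cong S$.
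\end{proof}

In the next theorem, spaces need not be Hausdorff. A space is {\it locally compact} if each point has a neighbourhood basis of quasi-compact sets. It is {\it sober} if each irreducible closed set is the closure of a unique point. A sober space is determined up to homeomorphism by its lattice $\mathcal O(X)$ of open sets.

\begin{thm}\label{Dini}
For a topological space $X$, the following are equivalent:
\begin{enumerate}
\item $X\cong\Prim(A)$ for a separable amenable \CA\ $A$;
\item $X\cong\Prim(B)$ for a separable \CA\ $B$;
\item $X$ is second countable, locally compact and sober.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (1) implies (2), and it is classical that (2) implies (3) (see 3.3 and 3.9.1 of \cite{Dix}).

Assume (3). Let $S_0=\mathcal O(X)$, ordered by inclusion, with union as addition. If a quasi-compact set lies between the open sets $U'$ and $U$, then $U'\ll U$. Fix a countable basis of $X$. By local compactness, every open set is the union of a sequence $U_1\subset U_2\subset\cdots$ of finite unions of basic open sets, with a quasi-compact set between each term and the next. It follows that $S_0$ is a countably based $\Cu$-semigroup. Axiom (O5) holds with $c=y$, and (O6) holds with $y'=x\cap y$ and $z'=x\cap z$.

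Since $U+U=U$, a functional on $S_0$ takes only the values $0$ and $\infty$. By second countability, there is a largest open set $V$ on which it vanishes. So $F(S_0)$ consists of the maps $\lambda_V$, $V\in\mathcal O(X)$, where $\lambda_V(U)=0$ if $U\subset V$ and $\lambda_V(U)=\infty$ otherwise. Moreover, $\lambda_V+\lambda_{V'}=\lambda_{V\cap V'}$.

By Theorem \ref{Main}, there is a separable amenable $A$ with $T(A)\cong F(S_0)$. Every element of $T(A)$ is then idempotent, hence of the form $\tau_J$. Since $\tau_J+\tau_{J'}=\tau_{J\cap J'}$, we obtain a bijection from the ideals of $A$ onto $\mathcal O(X)$ which preserves intersections. So $\mathcal O(\Prim(A))\cong\mathcal O(X)$ as lattices. Both spaces are sober, so they are homeomorphic.
\end{proof}

\begin{cor}\label{Cmodel}
For every separable \CA\ $B$, there is a separable amenable \CA\ $A$, all of whose ideals and quotients satisfy the UCT, such that
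\[
\Prim(A)\cong\Prim(B),\qquad T(A)\cong QT(B)\qquad\text{and}\qquad\Cu(A\otimes\cW)\cong\Cu(B\otimes\cW).
\]
\end{cor}

\begin{proof}
Theorem \ref{Main} gives $A$ with $T(A)\cong QT(B)$. Comparing idempotents, as in the last proof, gives the first isomorphism. Theorem \ref{Rob} gives the third.
\end{proof}

\begin{cor}\label{CO2}
The map $A\mapsto\Prim(A)$ is a bijection from the isomorphism classes of separable, amenable, stable, $\mathcal O_2$-stable \CA s onto the homeomorphism classes of second countable, locally compact, sober spaces.
\end{cor}

\begin{proof}
Injectivity is Kirchberg's classification theorem (\cite{K-O2}; see also \cite{Gabe}). Surjectivity follows from Theorem \ref{Dini}, since $\Prim(A\otimes\mathcal O_2\otimes\mathcal K)\cong\Prim(A)$.
\end{proof}

\begin{rem}\label{Rfinal}
The range theorem of \cite{GLN1} for simple algebras also prescribes $K$-theory and its pairing with traces. Theorem \ref{Main} prescribes only the ideals and the traces. For the algebras $A\otimes\cW$ nothing is lost, since all their ideals and quotients have zero $K$-theory. For general $\mathcal Z$-stable algebras, we do not determine which ideal-related $K$-theory can accompany a given cone. Nor do we decide whether every separable amenable \CA\ satisfies the UCT (see \cite{STW}). Corollary \ref{Cmodel} shows only that a counterexample could not be recognized from its ideal lattice and its cone of traces.
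\end{rem}

\end{document}
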